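\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ve{\varepsilon}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\N{\mathcal N}
\def\T{\mathcal T}
\def\lr#1{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

\title[Smoothness for Anderson-Bernoulli Hamiltonians]
{On smoothness at almost every energy for Anderson-Bernoulli Hamiltonians with arbitrary small coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider 1D lattice Schr\"odinger operators with a Bernoulli, or any other bounded nonconstant IID, potential. For every $K$ and every sufficiently small coupling, we show that at almost every energy in the bulk the Furstenberg measure has a $C^K$ density and the integrated density of states has a Taylor expansion of order $K$. No algebraic or Diophantine condition is imposed on the coupling.
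\end{abstract}

\maketitle

\section{\bf Introduction}

The purpose of this Note is to obtain smoothness of high order in the Anderson-Bernoulli (A-B) model without arithmetic assumptions on the disorder. Let
\be
(H\xi)_n=\xi_{n+1}+\xi_{n-1}+\lambda v_n\xi_n\qquad(n\in\mathbb Z),
\ee
where the $v_n$ are IID, bounded and not constant. In the A-B model $v_n=\pm1$ with equal probability. Denote by $\N$ the integrated density of states (IDS), and by $\nu_E$ the Furstenberg measure, that is, the unique stationary measure on $P_1(\R)$ for the transfer matrices
\be\label{tm}
g=\begin{pmatrix}E-\lambda v&-1\\1&0\end{pmatrix}.
\ee

The basic conjecture, recalled in the introduction of \cite{B3}, is that $\N$ becomes as smooth as one wishes when $\lambda\to0$. It is known for a countable set of couplings.

\begin{proposition}[Bourgain \cite{B1}]
Fix $\delta_0,C,K$. In the A-B model, $\N$ is $C^K$ on $[-2+\delta_0,2-\delta_0]$ if $\lambda$ is small enough and is an algebraic number of degree less than $C$, whose minimal polynomial has coefficients at most $|\lambda|^{-C}$ and a root of modulus at least $1$.
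\end{proposition}

The Furstenberg measures are then smooth as well, and these two facts are the input for the eigenvalue statistics in \cite{B3}. For general small $\lambda$, the H\"older exponent of $\N$ tends to $1$ by \cite{B2}. Kittle \cite{Ki} gave a criterion for absolute continuity of Furstenberg measures, which involves a separation condition on the matrix products. Recently Han \cite{H} proved Poisson statistics at every coupling for the eigenvalues unfolded by $\N$, by a method that does not address the smoothness of $\N$. We know of no smoothness result of higher order in the A-B model for a transcendental $\lambda$. Our result holds for all small couplings.

\begin{theorem}\label{main}
Fix the law of $v_n$, $\delta_0>0$ and $K\in\mathbb Z_+$. There is $\lambda_0>0$ such that for every $0<|\lambda|<\lambda_0$ and Lebesgue almost every $E\in[-2+\delta_0,2-\delta_0]$:
\begin{itemize}
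\item[(i)] $\nu_E$ has a strictly positive density of class $C^K$;
\item[(ii)] there are $c_1(E)>0,c_2(E),\dots,c_K(E)$ such that, as $h\to0$,
$$
\N(E+h)=\N(E)+\sum_{i=1}^Kc_i(E)h^i+O_E(|h|^{K+1}).
$$
\end{itemize}
\end{theorem}

By a theorem of Marcinkiewicz (\cite{Zy}, Ch.~XI), it follows that on this interval $\N$ agrees with a $C^K$ function outside a set of arbitrarily small measure.

Theorem \ref{main} falls short of the full conjecture. We do not show that the exceptional set of energies is empty, and so we do not claim that $\N$ is $C^K$ on an interval. Part (i) is an analogue of the Erd\H os-Kahane theorem on Bernoulli convolutions with parameter close to $1$ (see \cite{P-S-S}), whose proof relies on a convolution structure that is absent here.

As in \cite{B1}, smoothness comes from decay of the transfer operator at high frequency, obtained by the method of Bourgain and Gamburd \cite{B-G}. That method requires the random products not to concentrate, and this is where \cite{B1} uses algebraicity. We use the dependence on $E$ instead, in three steps.

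\begin{itemize}
\item[(1)] For small $\lambda$, many derivatives in $E$ of the transfer matrices behave like independent random variables (\S2, \S3).
\item[(2)] Zahl's Kakeya estimate for polynomial curves \cite{Z} converts this into non-concentration at a single typical energy (\S4). The dimension obtained does not depend on the number of derivatives used. This is in the spirit of the restricted projection theorem of \cite{G-G-W}.
\item[(3)] The products that have to be discarded have exponentially small probability, with a rate as large as we wish. This rate determines the order of smoothness (\S5, \S6).
\end{itemize}

After shifting $E$ and rescaling $\lambda$ we may assume $\E v=0$, $\E v^2=1$ and $\lambda>0$. We identify $P_1(\R)$ with $\R/\pi\mathbb Z$ and write $T_E\varphi=\E[\varphi\circ g]$. Standard facts on random matrix products may be found in \cite{B-L}.

\section{\bf Preliminary estimates}

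Fix $E_0=2\cos\kappa\in[-2+\delta_0,2-\delta_0]$. Set $\ve=\lambda/\sin\kappa$ and $E=E_0+\ve^2t\sin\kappa$. Conjugation by $\left(\begin{smallmatrix}1&-\cos\kappa\\0&\sin\kappa\end{smallmatrix}\right)$ turns \eqref{tm} into
\be\label{step}
\big(1+(\ve^2t-\ve v)\mathbf e\big)R_\kappa,\qquad \mathbf e=\begin{pmatrix}0&1\\0&0\end{pmatrix},
\ee
where $R_\kappa$ is the rotation by $\kappa$. A \emph{block} $B(t)$ is a product of $N_0=\lfloor\ve^{-2}\rfloor$ independent matrices \eqref{step}. Let $|B|$ be the maximum of $\|B(t)\|$ over complex $|t|\le2$.

Since $\E v=0$, one step multiplies $\E|\xi|^q$ by at most $1+C_q\ve^2$, for complex $|t|\le 3$. Together with the submean inequality this gives, uniformly in $\lambda$ and $E_0$,
\be\label{mom}
\E|B|^q\le C_q\qquad\text{for all }q\geq 2.
\ee

Let $G_k=SL_2(\R[z]/z^{k+1})$. This is a unimodular Lie group, whose elements we represent by polynomial matrices of degree at most $k$. Using the operator norm on $(\R[z]/z^{k+1})^2$, put
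$$
\lr x=(1+\|x-1\|)(1+\|x^{-1}-1\|).
$$
This function is submultiplicative, and the Haar measure of $\{\lr x\le R\}$ grows polynomially in $R$. Let $\mu_t$ be the law on $G_k$ of the jet of $z\mapsto B(t+z)$.

\begin{lemma}\label{L1}
{\rm(a)} There are $c,C>0$ such that for all small $\lambda$ and all $E$ in our range
$$
\Big\|T_E^N\varphi-\int\varphi\,d\nu_E\Big\|_\infty\le Ce^{-c\lambda^2N}\|\varphi\|_{C^1}.
$$
{\rm(b)} Given $k$ and $\Lambda_0$, let $\lambda$ be small enough. For every $E_0$ there are $\Lambda\ge\Lambda_0$, $0<\tau<\frac14$ and a positive function $q$ on $G_k$ such that
\be\label{q}
\int q\le2,\qquad q(x)\lesssim\lr x^{-\Lambda},\qquad q(yx)\le\lr y^\Lambda q(x),
\ee
\be\label{dom}
\mu_t^{*n}*q\le2^nq^{*(n+1)}\qquad(|t|\le2\tau,\ n\ge1).
\ee
The same holds, with another $q$, for the transposed blocks.
\end{lemma}

\begin{proof}
It suffices to take any sequence of parameters $(\lambda,E_0,t)$ with $\lambda\to0$, $t\to0$, and to prove the estimates with fixed constants along a subsequence.

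Write $\mathbf e=J+P$, with $J$ antisymmetric and $P$ symmetric, and let $P_\phi=R_\phi^{-1}PR_\phi$. Then
$$
B(t+z)=R_\kappa^{N_0}\prod_{i=N_0}^1\Big(1+\big(\ve^2(t+z)-\ve v_i\big)(J+P_{i\kappa})\Big).
$$
Pass to a subsequence along which $\kappa$, $R_\kappa^{N_0}$ and $(\kappa-\frac\pi2)/\ve^2$ converge, the last to some $\alpha\in[-\infty,\infty]$. Since $\kappa$ stays away from $\pi\mathbb Z$, the long averages of $P_{i\kappa}$ vanish. If $\alpha$ is infinite, those of $P_{i\kappa}\otimes P_{i\kappa}$ are rotation invariant. If $\alpha$ is finite, they equal $P_{\alpha u}\otimes P_{\alpha u}$ at time $u=\ve^2i$.

By the usual diffusion approximation \cite{K-P}, $\mu_t$ converges weakly. For finite $\alpha$, pass to the frame rotating with $R_{\alpha u}$. In both cases the limit is a fixed rotation times the position at time $1$ of an invariant diffusion on $G_k$. Its noise directions include $J$ and $P$, and its drift is $(z+\text{const})J$.

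Now $J,P$ generate $\mathfrak{sl}_2$, and brackets with the drift and with $\mathfrak{sl}_2$ produce successively all $z^i\mathfrak{sl}_2$. By H\"ormander's theorem \cite{Ho} the heat equation is hypoelliptic, so the limit has a continuous density $p$. Hypoellipticity bounds a solution at a point by its $L^1$ norm on a space-time neighborhood, uniformly by translation invariance. As the diffusion has all moments, $p(x)\lesssim_\Lambda\lr x^{-\Lambda}$ for every $\Lambda$.

For (a) take $k=0$. Furstenberg's theorem for $p$, weak convergence and \eqref{mom} give a fixed $N$ such that a product $g$ of $N$ blocks satisfies $\E\log|g\xi|\ge1$ for all unit $\xi$. By \eqref{mom}, $\E|g\xi|^{-2s}\le1-s$ for a fixed small $s>0$. For the sine distance, $d(g\xi,g\xi')=d(\xi,\xi')/(|g\xi||g\xi'|)$. Hence $T_E^{NN_0}$ contracts the $s$-H\"older seminorm by the factor $1-s$, and (a) follows.

For (b) let $q(x)=\sup_yp(y)\lr{xy^{-1}}^{-\Lambda}$. The last two properties in \eqref{q} are clear. The first holds for large $\Lambda$, since $q$ decreases to $p$ as $\Lambda\to\infty$.

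Let $\varphi>0$ satisfy $\varphi(yx)\le\lr y^\Lambda\varphi(x)$. The functions $y\mapsto\varphi(y^{-1}x)/\varphi(x)$ are locally equicontinuous and lie between $\lr y^{-\Lambda}$ and $\lr y^{\Lambda}$. By weak convergence and \eqref{mom}, far enough along the sequence we have for all such $\varphi$
$$
\mu_t*\varphi\le2\,p*\varphi\le2\,q*\varphi.
$$
This applies to each $\varphi=q^{*i}$, and \eqref{dom} follows by iteration. The transposed blocks have a limit density with the same properties.
\end{proof}

Until the end of \S5 we fix $0<a<1\le C_0$. A \emph{word} $w$ is a sequence of $n$ blocks with $\prod|B|\le e^{C_0n}$, and $g_w(t)$ is their product. We let $\P$ be the probability restricted to such sequences, so its total mass is at most $1$. Call $w$ \emph{expanding at $t$} if $\|g_w(t)\|\ge e^{an}$. Set $I_0=[-\tau,\tau]$.

In each statement, $\lambda$ is small in terms of the listed parameters and uniformly in $E_0$, $\tau$ is given by Lemma \ref{L1}, and then $n$ is large. Unlabelled constants $C$ may depend on everything except $n$.

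\begin{lemma}\label{L2}
Let $j\ge1$, $0<\theta,h\le1$ and $r=e^{-\theta n}$. Let $t_1,\dots,t_{3j}\in[-2\tau,2\tau]$ have mutual distances $\asymp r$, and let $\ell_i$ be unit row vectors. Then
$$
\P\big[\,\|\ell_ig_w(t_i)\|\le Ce^{-hn}\|g_w(t_i)\|\text{ for all }i\,\big]\le C4^ne^{-jhn+j^2\theta n}.
$$
The same holds for the transpose of $g_w$.
\end{lemma}

\begin{proof}
Use jets at $t_1$ and put $z_i=t_i-t_1$. Take $k\ge j$ with $r^{k+1}\le e^{-10(C_0+1)n}$. All matrices below have norm $O(e^{(C_0+1)n})$. So the errors made by truncating Taylor series, or by treating evaluation at $z_i$ as multiplicative, are negligible.

If $w$ is in our event, its jet multiplied on the right by a fixed small ball lies in
$$
S=\{x:\ \|x\|\le Ce^{C_0n},\ \|\ell_ix(z_i)\|\le Ce^{-hn}\|x(z_i)\|\text{ for all }i\}.
$$
By \eqref{dom} the probability is at most
$$
C2^n\int_Sq^{*(n+1)}\le C4^n\sup_y\int q(x)1_S(xy)\,dx.
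$$
The range $\lr x>e^{hn}$ contributes $O(e^{-jhn})$ to the last integral if $\Lambda_0$ is large.

Fix $y$, and let the unit vector $\xi_i$ point along the longest axis of the image of the unit disc under $y(z_i)$. If $\lr x\le e^{hn}$ and $xy\in S$, then
\be\label{small}
|\ell_ix(z_i)\xi_i|\le Ce^{-hn}\lr x\qquad\text{for all }i.
\ee
Let $X_1,X_2,X_3$ be a basis of $\mathfrak{sl}_2$ made of nilpotent matrices. For each $i$, one of them satisfies
\be\label{big}
|\ell_iXx(z_i)\xi_i|\gtrsim\lr x^{-1}.
\ee
So these $x$ fall into boundedly many sets $S'$, on each of which \eqref{big} holds with a fixed $X$ for $j$ fixed indices.

Replace $x$ by $(1+Q(z)X)x$, where $Q$ is a polynomial of degree less than $j$ with coefficients in $[-1,1]$. This changes $q(x)$ and $\lr x$ by bounded factors. It does not change the left side of \eqref{big}, because $X^2=0$. It adds $Q(z_i)\ell_iXx(z_i)\xi_i$ to the expression in \eqref{small}.

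Thus $(1+QX)x\in S'$ confines $j$ of the values $Q(z_i)$ to intervals of length $Ce^{-hn}\lr x^2$. By the Vandermonde determinant, these $Q$ have measure at most $C(e^{-hn}\lr x^2)^jr^{-j^2}$. Averaging over $Q$ and using the invariance of Haar measure,
$$
\int_{S'}q\le Ce^{-jhn}r^{-j^2}\int q(x)\lr x^{2j}dx.
$$
The last integral is finite for large $\Lambda_0$.
\end{proof}

\begin{lemma}\label{L3}
Let $B_0\geq 1$, let $x\ge2B_0+2$ be an integer, and set $\theta=(2B_0+2)/x$, $r=e^{-\theta n}$.

{\rm(a)} Let $F$ be holomorphic and $O(e^{B_0n})$ on $|t|\le2$. Suppose $|F|\le e^{-x\rho}$ on an interval $I\subset I_0$ of length $\asymp e^{-\rho}$, where $\rho\ge n$. Then $|F|\le1$ within distance $O(r)$ of $I$.

{\rm(b)} Let $w$ be expanding at some point of an interval of length $\asymp r$ that meets $I_0$. Among any fixed number of equally spaced points of that interval, at most $d=\lceil(C_0+1)/\theta\rceil$ satisfy $\|g_w\|<e^{an/2}$.
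\end{lemma}

\begin{proof}
(a) The Taylor polynomial of degree $x-1$ at the center of $I$ is $O(e^{B_0n-x\rho})$ on $I$. So its coefficients of order $i\le x/2$ are $O(e^{B_0n-x\rho/2})=O(e^{-n})$. The terms of order greater than $x/2$ in the series contribute $O(e^{B_0n}r^{x/2})=O(e^{-n})$.

(b) On the interval, $g_w$ is within $1$ of a polynomial of degree $d$. If it were less than $e^{an/2}$ at $d+1$ of the points, Lagrange interpolation would make it $O(e^{an/2})$ everywhere on the interval.
\end{proof}

\section{\bf Near coincidences}

We first show that transfer matrices rarely agree on a whole interval of energies.

\begin{lemma}\label{L4}
There are $0<c_0<1$ and $x_0$, depending only on $a,C_0$, with the following property for any given $L_1$. Let $I\subset I_0$ have length $\asymp e^{-\rho}$, with $\rho\ge n$, and let $x_0\rho\le m\le L_1n$. Let $W$ be a set of words, each expanding at some point of $I$, such that $\|g_w-g_{w'}\|\le e^{-m}$ on $I$ for all $w,w'\in W$. Then
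$$
\P(W)\le e^{-c_0mn/\rho}.
$$
\end{lemma}

\begin{proof}
Fix $w_0\in W$. Apply Lemma \ref{L3} with $B_0=C_0$ and $x=\lfloor m/\rho\rfloor$, and put $j=\lfloor a/(4\theta)\rfloor$. By (a), $\|g_w-g_{w_0}\|\le1$ on an interval of length $\asymp r$ containing $I$. By (b), this interval contains $3j$ points $t_i$, at mutual distances $\asymp r$, where $\|g_{w_0}(t_i)\|\ge e^{an/2}$.

Choose unit $\ell_i$ with $\|\ell_ig_{w_0}(t_i)\|\le1$. Every $w\in W$ is then in the event of Lemma \ref{L2} with $h=a/2$. Hence $\P(W)\le C4^ne^{-jan/4}$, and $j$ is comparable to $m/\rho$ with constants depending only on $a,C_0$. Only finitely many values of $x$ occur, so one choice of $\lambda_0$ serves for all.
\end{proof}

Next we consider cosets of subgroups at a single energy. Let $d$ be the chordal distance on $P_1(\mathbb C)$.

\begin{proposition}\label{P3}
Given $A\geq 1$ there is $L_0=L_0(a,C_0,A)$ such that for $t\in I_0$ outside a set of measure $e^{-n}$, and for all $y,y'\in P_1(\mathbb C)$,
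$$
\P\big[w\text{ is expanding at }t,\ d(g_w(t)y,y')\le e^{-L_0n}\big]\le e^{-An}.
$$
\end{proposition}

\begin{proof}
For $2\times2$ matrices $g_1,g_2,g_3$, define a matrix $Z$ by $\operatorname{tr}(ZX)=\det(g_1,g_2,g_3,X)$, the determinant being that of four vectors in $\mathbb C^4$. Put $F(g_1,g_2,g_3)=\det Z$. This polynomial is homogeneous of degree two in each $g_i$. It vanishes if all three $g_i$ lie in a hyperplane $\{X:Xy\wedge y'=0\}$, since $Z$ then has rank at most one.

On matrices of rank one,
\be\label{F}
F(u_1v_1^T,u_2v_2^T,u_3v_3^T)=c\prod_{i<l}(u_i\wedge u_l)(v_i\wedge v_l),\qquad c\ne0.
\ee
Indeed, up to a constant the right side is the only $SL_2\times SL_2$ invariant of these degrees, and three generic matrices of rank one lie in no hyperplane of the above form.

Let $\rho=(3A+2)n$ and $L_0=x(3A+2)+6C_0+1$, with $x$ to be chosen. For three independent words write $F(t)=F(g_{w_1}(t),g_{w_2}(t),g_{w_3}(t))$. If the proposition fails, there is a set of $(t,w_1,w_2,w_3)$ of measure at least $e^{-(3A+1)n}$ on which the three words are expanding at $t$ and $|F(t)|\le e^{-x\rho}$.

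As $F(t)$ is a polynomial of degree $O(n)$, its sublevel set has $O(n)$ components. Those shorter than $e^{-\rho}$ contribute negligibly. Cover $I_0$ by $O(1/r)$ intervals of length $r$, with $r$ as in Lemma \ref{L3} for $B_0=6C_0$. By part (a) of that lemma, with probability at least $\frac12e^{-(3A+1)n}$ one of these intervals has the following property: $|F|\le1$ on it, and each of the three words is expanding at some point of it.

Take $3d+18j$ equally spaced points in such an interval, with $d$ as in Lemma \ref{L3}(b). At $18j$ of them all three norms are at least $e^{an/2}$. There
$$
g_{w_i}/\|g_{w_i}\|=u_iv_i^T+O(e^{-an})
$$
with unit $u_i,v_i$, so one of the six factors in \eqref{F} is $O(e^{-an/6})$. The same factor is small at $3j$ of the points. Condition on one of the two words involved in this factor, and apply Lemma \ref{L2}, or its transposed form, to the other. The total probability is at most
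$$
Cr^{-1}4^ne^{-jan/6+j^2\theta n}.
$$
Choose $j$ with $ja/12\ge3A+5$, and then $x$ so large that $j\theta\le a/12$. This gives a contradiction.
\end{proof}

\section{\bf A dimension estimate}

We use the following theorem of Zahl \cite{Z}, in the special case of polynomial graphs. Let $\mathcal F$ be a finite family of real polynomials of degree at most $k$ with bounded coefficients. Assume that each ball of radius $r\ge\delta$ in coefficient space contains at most $Cr/\delta$ members. Let $F^\delta$ be the vertical $\delta$-neighborhood of the graph of $F$ over $[0,1]$. Then for every $\epsilon>0$
\be\label{Zahl}
\Big\|\sum_{F\in\mathcal F}1_{F^\delta}\Big\|_{\frac{k+1}k}\lesssim_{k,\epsilon,C}\delta^{-\epsilon}(\delta\,\#\mathcal F)^{\frac k{k+1}}.
\ee

Put $f_w=e^{-C_0n}g_w$. Let $I\subset I_0$ have length $\asymp e^{-\rho}$, with $\rho\ge n$, and let $\delta=e^{-m}$ with $8\rho\le m\le L_1n$. Rescale $I$ to $[0,1]$. The entries of $f_w$ are then within $\delta$ of their Taylor polynomials $p_0,\dots,p_3$ of degree $d=\lceil m/\rho\rceil$, whose coefficients are bounded by $1$. Set
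$$
F_w(u)=\sum_{i=0}^3u^{i(d+1)}p_i(u).
$$
This has degree at most $k$, where $k+1=4(d+1)\le5m/\rho$.

Divide coefficient space into cubes of side $\sqrt\delta$. The words whose $F_w$ lie in one cube form an \emph{$(I,\delta)$-class}. Within a class, $\|f_w-f_{w'}\|\le C\sqrt\delta$ on $I$.

\begin{lemma}\label{L5}
Let $\sigma$ be a measure on words, of total mass at most $1$, that gives mass at most $1/M$ to each $(I,\delta)$-class, where $M\le\delta^{-1/2}$. Let $\Omega$ be a set of pairs $(t,w)$ with $t\in I$. Suppose that for each $t$ the set $\{f_w(t):(t,w)\in\Omega\}$ is covered by $Q\le M$ balls of radius $C\delta$. Then
$$
(dt\times\sigma)(\Omega)\le e^{o(n)}|I|\,(Q/M)^{\rho/5m}.
$$
\end{lemma}

\begin{proof}
We may assume that $M$ is an integer. Represent the classes by disjoint subintervals of $[0,1]$ whose lengths are their masses, and sample at the points of a randomly shifted grid of step $1/M$. This gives a random family of at most $M$ words, with $O(1)$ in each class and with mean counting measure $M\sigma$. A ball of radius $r\le\sqrt\delta$ contains $O(1)$ of the sampled $F_w$, and a larger one contains at most $M\le r/\delta$. So \eqref{Zahl} applies.

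Let $\Omega^w\subset[0,1]$ be the rescaled section of $\Omega$. Let $U$ be the union, over the sample, of the parts of $F_w^\delta$ above $\Omega^w$. Then $|U|\le CQ\delta$, and H\"older's inequality gives
$$
\delta\sum_w|\Omega^w|\le\int_U\sum_w1_{F_w^\delta}\le e^{o(n)}(Q\delta)^{\frac1{k+1}}(\delta M)^{\frac k{k+1}}.
$$
Take expectations and divide by $\delta M$.
\end{proof}

In the next statement it is essential that $A$ is arbitrary and that $\eta$ does not depend on $L_1$. One application of Lemma \ref{L5} gives only a fixed small $A$. We therefore apply it at two scales, chosen by pigeonholing.

\begin{proposition}\label{P4}
Given $A\geq1$ there are $\eta>0$ and $L_0$, depending only on $a,C_0,A$, such that the following holds for any given $L_1$. For $t\in I_0$ outside a set of measure $e^{-n}$, for every integer $m\in[L_0n,L_1n]$, and for every union $U$ of at most $e^{\eta m}$ balls of radius $e^{-m}$,
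$$
\P[w\text{ is expanding at }t,\ g_w(t)\in U]\le e^{-An}.
$$
\end{proposition}

\begin{proof}
Fix $m$, and put $\delta=e^{-m}$ and $A_1=A+3$. Divide the space of matrices into cubes of side $\delta$. Let $\Omega$ be the set of $(t,w)$ such that $w$ is expanding at $t$ and the cube containing $g_w(t)$ has probability at least $e^{-2\eta m}$ at this $t$. There are at most $e^{2\eta m}$ such cubes for each $t$.

It suffices to prove that $|\Omega|\le e^{-A_1n}$, where $|\cdot|$ denotes $dt\times\P$. Indeed, Markov's inequality then handles $\Omega$, and the other cubes meeting $U$ have total probability $O(e^{-\eta m})$.

Assume $|\Omega|>e^{-A_1n}$. Choose
$$
c=\frac{c_0}{20},\quad \beta=\frac c{10},\quad D=\Big\lceil\frac{10(2A_1+1)}c\Big\rceil,\quad p=\Big\lceil\frac{2A_1}\beta\Big\rceil,\quad \eta=\frac c4D^{-p},
$$
and let $\rho_i=D^in$ for $0\le i\le p$. We take $L_0$ large in terms of these constants. Use nested dyadic partitions of $I_0$ into intervals of length $\asymp e^{-\rho_i}$, called intervals of level $i$. Let $d_i(t,w)$ be the density of the section $\Omega^w$ in the interval of level $i$ containing $t$.

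On at least half of $\Omega$, all $d_i$ exceed $|\Omega|/(2p+2)$. At such a point $d_{i+1}\le e^{\beta n}d_i$ for some $i<p$, since $d_p\le1$. Hence there are $i<p$, a number $0<d\le1$ and a set $\Omega_1\subset\Omega$ with $|\Omega_1|\ge|\Omega|/(Cn)$, on which
\be\label{dens}
d\le d_i<2d,\qquad d_{i+1}\le2e^{\beta n}d.
\ee
Set $M=e^{cmn/\rho_i}$. Then $e^{2\eta m}\le M^{1/2}$ and $M^2\le\delta^{-1/4}$.

\smallskip\noindent
{\bf The finer scale.} For an interval $I'$ of level $i+1$, call an $(I',\delta)$-class \emph{heavy} if its probability exceeds $1/M$. Apply Lemma \ref{L5} on each $I'$ to the restriction of $\P$ to the other classes. The part of $\Omega$ outside heavy classes has measure at most
$$
e^{o(n)}M^{-\rho_{i+1}/10m}=e^{o(n)-cDn/10}\le e^{-2A_1n}.
$$
So the part $\Omega_2$ of $\Omega_1$ in heavy classes has measure at least $|\Omega|/(Cn)$.

Let $\Omega'$ be the union of the sets $I'\times\{w\}$ that meet $\Omega_2$. Each $I'$ has at most $M$ heavy classes. Hence, for every $t$, the set $\{f_w(t):(t,w)\in\Omega'\}$ is covered by $M$ balls of radius $C\sqrt\delta$.

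\smallskip\noindent
{\bf The coarser scale.} For an interval $I$ of level $i$, let $W_I$ be the set of $w$ for which $\Omega^w$ has density in $[d,2d)$ in $I$. Put $\Sigma=\sum_I|I|\,\P(W_I)$. Then $\Omega'\subset\bigcup_I I\times W_I$, and
$$
d\,\Sigma\le|\Omega|,\qquad \Sigma\ge\tfrac12|\Omega_1|\ge\frac{e^{-A_1n}}{Cn}.
$$
By \eqref{dens},
$$
|\Omega'|\ge\frac{|\Omega_2|}{2e^{\beta n}d}\ge\frac{e^{-\beta n}}{Cn}\,\Sigma.
$$
The intervals with $\P(W_I)<e^{-2A_1n}$ contribute negligibly to this. So there is an $I$ with $\P(W_I)\ge e^{-2A_1n}$ such that $\Omega'$ occupies a proportion at least $e^{-2\beta n}$ of $I\times W_I$.

Every word of $W_I$ is expanding somewhere in $I$. Within an $(I,\sqrt\delta)$-class, $\|g_w-g_{w'}\|\le e^{-m/5}$ on $I$. By Lemma \ref{L4}, the measure $\sigma=\P(\,\cdot\,|W_I)$ gives each such class mass at most $e^{2A_1n}M^{-4}\le M^{-2}$.

Apply Lemma \ref{L5} with $\sqrt\delta,M^2,M$ in place of $\delta,M,Q$. The proportion occupied by $\Omega'$ is at most
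$$
e^{o(n)}M^{-2\rho_i/5m}=e^{o(n)-4\beta n}.
$$
This is a contradiction.
\end{proof}

\section{\bf Decay at high frequency}

We need the flattening lemma of Benoist and de Saxc\'e \cite{B-S}, in the form given for noncompact groups in \cite{B-I-S}, \S4. Let $P_\delta$ be the normalized indicator of the $\delta$-ball in $PSL_2(\R)$. Given $\alpha,\chi>0$, there are $\beta>0$ and a neighborhood of the identity such that the following holds for small $\delta$. Let $\mu$ be a symmetric probability measure on that neighborhood, with $\|\mu*P_\delta\|_2\ge\delta^{-\alpha}$. Suppose that $\mu*\mu$ gives mass at most $\delta^{-\beta}r^\chi$ to the $r$-neighborhood of every proper closed connected subgroup, for all $r\ge\delta$. Then
\be\label{flat}
\|\mu*\mu*P_\delta\|_2\le\delta^\beta\|\mu*P_\delta\|_2.
\ee

For $s\ge1$ let $\Pi_s$ be the projection of $L^2(P_1(\R))$ on the Fourier modes $e_l$ with $e^{s-1}\le|l|<e^s$. Let $\Pi_0$ be the projection on the constants. Let $\sigma_t$ be the image under $w\mapsto g_w(t)$ of $\P$ restricted to the words expanding at $t$.

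\begin{proposition}\label{P5}
Given $C_3$ and $A\geq1$, fix $L$ sufficiently large in terms of $a,C_0,C_3,A$, and let $\lambda$ be small. For almost every $t\in I_0$ the following holds for all large $n$. If $\gamma_0,\dots,\gamma_3\in SL_2(\R)$ have norm at most $e^{C_3n}$, and $\varphi=\Pi_s\varphi$ with $Ln/8\le s\le3Ln$, then
$$
\Big\|\int\varphi\circ(\gamma_0h_1\gamma_1h_2\gamma_2h_3\gamma_3)\,d\sigma_t(h_1)d\sigma_t(h_2)d\sigma_t(h_3)\Big\|_2\le e^{-An}\|\varphi\|_2.
$$
\end{proposition}

\begin{proof}
Let $C_4=4C_3+3C_0$. The product $g=\gamma_0h_1\gamma_1h_2\gamma_2h_3\gamma_3$ has norm at most $e^{C_4n}$, and so has composition with $g$ on $L^2$. Put $A'=A+C_4+2$. By the Borel-Cantelli lemma we may assume the conclusions of Propositions \ref{P3} and \ref{P4}, with $A'$ and $L_1=7L$.

Set $\chi=\eta/30$. The constants $L_2,C_5,C_6$ below do not depend on $L$ or $\lambda$.

\smallskip\noindent
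{\bf Step 1.} {\sl After removing a set of triples $(h_1,h_2,h_3)$ of mass at most $e^{-(A'-1)n}$, the image $\omega$ of the remaining measure under the map to $g$ satisfies
\be\label{nc}
\omega\{g:d(gy,y')\le e^{-m}\}\le2e^{-\chi m}
\ee
for all $y,y'\in P_1(\mathbb C)$ and all integers $m\in[L_2n,7Ln]$.}

Fix $m$, and put $r=e^{-m/2}$ and $b=e^{-m/10}$. We attach to each matrix $h$ at most three points of $P_1(\mathbb C)$, called its labels. At the start there are none. For a pair $(y,y')$, let $Y(y,y')$ be the set of $h$ such that
\begin{itemize}
\item $h$ has fewer than three labels,
\item $d(hy,y')\le r$, and
\item $y$ is at distance more than $b$ from the labels of $h$.
\end{itemize}
As long as some $Y(y,y')$ has $\sigma_t$-mass greater than $e^{-\chi m}$, give the label $y$ to all its elements. This stops after at most $3e^{\chi m}$ steps. Then
\be\label{lab}
\sigma_t(Y(y,y'))\le e^{-\chi m}\qquad\text{for all }y,y'.
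\ee

Suppose $h,\tilde h$ received three labels at the same three steps. The quadratic form $y\mapsto y\wedge h^{-1}\tilde hy$ is $O(re^{4C_0n})$ at three $b$-separated unit vectors. Hence the traceless part of $h^{-1}\tilde h$ is $O(rb^{-2}e^{4C_0n})$, and $\tilde h$ is within $e^{-m/4}$ of $\pm h$. So the matrices with three labels are covered by $O(e^{3\chi m})$ balls of radius $e^{-m/4}$. By Proposition \ref{P4} their mass is at most $e^{-A'n}$.

Remove the triples in which $h_1$ or $h_3$ has three labels. Remove also those in which $\gamma_1h_2\gamma_2h_3$ sends a label of $h_3$ to within $\sqrt b$ of a label of $h_1$. Conditioning on $h_1,h_3$ and applying Proposition \ref{P3} to $h_2$, the latter have mass at most $4e^{-A'n}$.

Consider a remaining triple with $d(gy,y')\le e^{-m}$.
\begin{itemize}
\item If $\gamma_3y$ is farther than $b$ from the labels of $h_3$, then $h_3\in Y(\gamma_3y,y'')$, where $y''$ depends only on $h_1,h_2$.
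\item Otherwise $y'''=\gamma_1h_2\gamma_2h_3\gamma_3y$ is farther than $b$ from the labels of $h_1$, and $h_1\in Y(y''',\gamma_0^{-1}y')$.
\end{itemize}
By \eqref{lab}, each case has mass at most $e^{-\chi m}$. Carrying out the removal for all $O(n)$ values of $m$ completes Step 1.

\smallskip\noindent
{\bf Step 2.} Partition the support of $\omega$ into at most $e^{C_5n}$ sets, each contained in a right translate $\mathcal Ug_*$ of the ball $\mathcal U$ of radius $e^{-A'n}$ about the identity. Discard the sets of mass less than $e^{-(C_5+A')n}$. On a remaining set write $g=ug_*$, and let $\tilde\omega$ be the normalized law of $u$.

Let $U_u\varphi=\sqrt{u'}\,\varphi\circ u$, where $u'$ is the derivative on the circle. This operator is unitary, and for $u\in\mathcal U$ it differs from composition with $u$ by $O(e^{-A'n})$ in norm. It therefore suffices to show, for $\|\varphi\|_2=1$, that
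\be\label{goal}
\|U_{\tilde\omega}\varphi\|_2\le e^{-c's}
\ee
with $c'>0$ depending only on $\chi$, and then to take $L\ge8A'/c'$.

Set $\delta=e^{-2s}$, and let $\mu$ be the convolution of $\tilde\omega$ with its reflection, so that $U_\mu=U_{\tilde\omega}^*U_{\tilde\omega}$. By \eqref{nc},
$$
\tilde\omega\{u:d(uy,y')\le r\}\le e^{C_6n}r^\chi\qquad(r\ge\delta).
$$
By conditioning on all factors but one, any fixed convolution power of $\mu$ satisfies the same bound up to a constant. Every proper closed connected subgroup fixes a point of $P_1(\mathbb C)$. Thus, if $L$ is large, these powers satisfy the non-concentration hypothesis for \eqref{flat} with $\alpha=\frac1{12}$. Iterating \eqref{flat} gives $p=2^i$, bounded in terms of $\chi$, with
$$
\|\mu^{*p}*P_\delta\|_2\le e^{s/6}.
$$

Next we claim that
\be\label{mix}
\int_{\|u\|\le2}|\lr{U_u\varphi,\varphi}|^2du\lesssim e^{-2s/3}.
\ee
Write $u=R_\phi D_\varrho R_{\phi'}$ with $D_\varrho=\operatorname{diag}(e^\varrho,e^{-\varrho})$. The mean over $\phi,\phi'$ of the integrand equals
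$$
\sum_{l,l'}|\hat\varphi(l)|^2|\hat\varphi(l')|^2|\lr{U_{D_\varrho}e_l,e_{l'}}|^2.
$$
The circle map $D_\varrho$ satisfies $|D_\varrho''|+|D_\varrho'''|\gtrsim\varrho$. By van der Corput's lemma the inner products are $O((|l|\varrho)^{-1/3})$. Integrating in $\varrho$ gives \eqref{mix}.

Finally, $\|U_{P_\delta}\varphi-\varphi\|_2\lesssim\delta e^s$. By the spectral theorem, the Cauchy-Schwarz inequality and \eqref{mix},
$$
\|U_{\tilde\omega}\varphi\|_2^{2p}\le\lr{U_{\mu^{*p}}\varphi,\varphi}\lesssim e^{s/6}e^{-s/3}+e^{-s}.
$$
This proves \eqref{goal}.
\end{proof}

\section{\bf Smoothness}

Let $\T=T_E^{N_0}$ be the operator of one block, in the coordinates of \S2. By Lemma \ref{L1}(a),
\be\label{con}
\Big\|\T^N\varphi-\int\varphi\,d\nu_E\Big\|_\infty\lesssim e^{-c_*N}\|\varphi\|_{C^1},
\ee
with $c_*>0$ independent of $\lambda$ and $E_0$. Fix a large integer $K'$ and let $C_1=\lceil(K'+2)/c_*\rceil$.

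\begin{proposition}\label{P6}
Let $\lambda$ be small in terms of $K'$. For almost every $t\in I_0$ and all large $m$,
$$
\|\Pi_{s'}\T^N\Pi_s\|\le e^{-K'm}
$$
whenever $\max(s,s')=m$, $\min(s,s')\le m/4$ and $N\le C_1m$.
\end{proposition}

\begin{proof}
For an integer $q\ge3$, composition with $g$ and its adjoint have norm $O_q(\|g\|^{3q})$ on the Sobolev space $H^q$. Hence
\be\label{sob}
\|\Pi_{s'}((\Pi_s\varphi)\circ g)\|_2\lesssim_q\|g\|^{3q}e^{-q|s-s'|}\|\varphi\|_2.
\ee
By \eqref{mom} there are constants $C_q'$, independent of $\lambda$, with
\be\label{crude}
\|\Pi_{s'}\T^l\Pi_s\|\le e^{C'_ql-q|s-s'|}\qquad(l\ge1).
\ee
Choose an integer $K_1\ge2(C_3'C_1+K')+3$, and set
$$
C_2=1+C'_{2K_1}/K_1,\qquad A_2=K_1C_2,\qquad a_1=\frac1{8C_1}.
$$
Let $n=\lfloor m/L\rfloor$ and $\ell=Jn$. The integer $J$, and then $L\ge8C_2J$, are chosen below. We claim that
\be\label{claim}
\|\Pi_{s'}\T^\ell\Pi_s\|\le e^{-A_2\ell}\qquad\text{if }\ \frac m8\le s\le2m,\quad|s-s'|\ge a_1\ell.
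\ee

Take $a=a_1/16$ and $C_0=a_1J/32$. Cut the $\ell$ blocks into $J$ pieces of $n$ blocks, and let $g$ be the full product. There are three cases.

\smallskip\noindent
{\bf Case 1.} {\sl Some piece has $\prod|B|>e^{C_0n}$.} By \eqref{mom} and the inequalities of Cauchy-Schwarz and Markov, the contribution is at most
$$
C_2^*{}^{\,\ell}\big(JC_q^ne^{-qC_0n}\big)^{1/2},
$$
where $C_2^*$ is a bound for $\E|B|^2$. This is at most $e^{-2A_2\ell}$ if we take first $q$ and then $J$ large.

\smallskip\noindent
{\bf Case 2.} {\sl All pieces are words, and at most two are expanding at $t$.} Then $\|g\|\le e^{2C_0n+a\ell}=e^{a_1\ell/8}$. By \eqref{sob} with large $q$, the contribution is at most $e^{-2A_2\ell}$.

\smallskip\noindent
{\bf Case 3.} {\sl All pieces are words, and at least three are expanding at $t$.} Fix the positions of the first three such pieces, and condition on all other pieces. Proposition \ref{P5}, with $C_3=JC_0$ and $A=2A_2J$,  bounds the contribution by $J^3e^{-2A_2\ell}$. This determines $L$ and $\lambda_0$, and proves \eqref{claim}.

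\smallskip
Now write $\T^N$ as a product of $R$ factors, all equal to $\T^\ell$ except for one shorter factor. The number $R$ is bounded independently of $m$. Insert $\sum_s\Pi_s$ between the factors, and consider one resulting sequence $s=s_0,\dots,s_R=s'$. Call a step \emph{long} if either
\begin{itemize}
\item $|s_{i+1}-s_i|\ge C_2\ell$, or
\item it belongs to a full factor, meets $[m/4,m]$, and $|s_{i+1}-s_i|\ge a_1\ell$.
\end{itemize}
By \eqref{crude} with $q=2K_1$ and by \eqref{claim}, a long step has norm at most $e^{-K_1|s_{i+1}-s_i|}$.

The steps cover $[m/4,m]$. Those that are not long cover at most $a_1N+C_2\ell\le m/4$ of it, so the long steps have total length at least $m/2$. Use \eqref{crude} with $q=3$ for the other steps. The sequence then contributes at most
$$
e^{C_3'N-(K_1-1)m/2}\prod_ie^{-|s_{i+1}-s_i|}\le e^{-(K'+1)m}\prod_ie^{-|s_{i+1}-s_i|}.
$$
Summing over the sequences proves the proposition.
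\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $K'$ large in terms of $K$. Proposition \ref{P6} holds almost everywhere in a neighborhood of each $E_0$, with $\lambda_0$ independent of $E_0$. Fix an energy $E$ at which it holds.

(i) Let $e^{m-1}\le|l|<e^m$ and $N=C_1m$. By \eqref{con}, $\int e_l\,d\nu_E$ differs from the Lebesgue mean of $\T^Ne_l$ by $O(e^{-K'm})$. That mean is $O(e^{-K'm})$ by Proposition \ref{P6} with $s'=0$. So $\nu_E$ has a density of class $C^{K'-2}$.

By stationarity and continuity, the open set where this density is positive is mapped into itself by every matrix \eqref{tm} with $v$ in the support of its law. For fixed $v$ and almost every $E$, this matrix is conjugate to an irrational rotation. The set is then the whole circle.

(ii) Let $\varphi\in C^r$ with $8\le r\le K'$, and put
$$
\psi=\sum_{N\ge0}\Big(T_E^N\varphi-\int\varphi\,d\nu_E\Big),\qquad\text{so that}\qquad\psi-T_E\psi=\varphi-\int\varphi\,d\nu_E.
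$$
We claim that $\psi\in C^{\lfloor r/4\rfloor-1}$. Since $T_E$ preserves smoothness, it suffices to treat the same series with $\T$ in place of $T_E$. Apply $\Pi_m$ to it.
\begin{itemize}
\item The terms with $N>C_1m$ sum to $O(e^{-K'm})$, by \eqref{con}.
\item For $N\le C_1m$, the pieces $\Pi_s\varphi$ with $s\le m/4$ are handled by Proposition \ref{P6}.
\item The remaining part of $\varphi$ has sup norm $O(e^{-(r-1)m/4})$, and $\T$ does not increase sup norms.
\end{itemize}
The total is $O(m^2e^{-(r-1)m/4})$ in $L^2$, which proves the claim.

By stationarity of $\nu_{E+h}$,
$$
\int\varphi\,d\nu_{E+h}=\int\varphi\,d\nu_E+\int(T_{E+h}-T_E)\psi\,d\nu_{E+h}.
$$
Taylor's formula expands $(T_{E+h}-T_E)\psi$ in positive powers of $h$, with coefficients as smooth as we wish if $r$ is large. By induction on $j\le K$, the function $h\mapsto\int\varphi\,d\nu_{E+h}$ therefore has a Taylor expansion at $0$ with remainder $O(|h|^{j+1})$, provided $\varphi\in C^{r_j}$. Here $r_j$ depends only on $j$, and we take $K'\geq r_K+K+3$.

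It remains to express $\N$ by such integrals. We use the known relation between the IDS and masses of arcs (see \cite{H}, \S2.3). Work in the coordinate $x=\xi_{n+1}/\xi_n$, in which $gx=E-\lambda v-1/x$. Sturm's theorem gives $1-\N(E)=\nu_E(x<0)$.

Let $\check\nu$ be the image of $\nu_E$ under $x\mapsto1/x$, and let $\Phi(x)=\check\nu((-\infty,x])$. The measure $\check\nu$ is stationary for the inverse maps, and $g$ sends the positively oriented arc from $0$ to $x$ onto $(-\infty,gx]$. Hence
$$
\E\,\Phi(E-\lambda v-1/x)=\Phi(x)-\Phi(0)+1_{x<0},\qquad\Phi(0)=1-\N(E).
$$
Integrating against $\nu_{E+h}$ and using its stationarity, we get
\be\label{inc}
\N(E+h)-\N(E)=\int\big(\Phi(x)-\Phi(x-h)\big)\,d\nu_{E+h}(x).
\ee
The integrand is the signed $\check\nu$-mass of the arc from $x-h$ to $x$. By (i) it is a $C^{K'-2}$ function of $(x,h)\in P_1(\R)\times\R$, and it vanishes at $h=0$. Expanding it in $h$ and applying the previous paragraph to each coefficient gives the expansion in (ii). Finally $c_1(E)=\int\Phi'\,d\nu_E>0$, by (i).
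\end{proof}

\end{document}
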